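\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Finite-Time Blowup of Electric Fields]{Finite-Time Blowup of Electric Fields and Collision of Perfect Conductors in a Viscous Fluid in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
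The electric field between two perfect conductors at distance $\e$ in three dimensions has size $(\e|\log\e|)^{-1}$, multiplied by a blowup factor. If the conductors are suspended in a viscous fluid, then $\e$ is an unknown, and viscosity opposes contact. We prove that the concentrated field closes the gap in finite time. For two smooth strictly convex conductors in a Navier--Stokes fluid with no-slip conditions, every touching configuration with nonzero blowup factor captures all nearby weak solutions of bounded energy. At the collision time $T$ the gap is asymptotic to a multiple of $(T-t)|\log(T-t)|^{-2}$, and the field to a multiple of $|\log(T-t)|(T-t)^{-1}$. Both constants are explicit in the viscosity, the curvatures and the blowup factor. We also prove collision from arbitrary distances whenever the total energy is below that of the separated bodies. This holds for convex bodies with charges $\pm Q$, for charged balls, and for neutral balls in a uniform field.
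\end{abstract}

\maketitle

\section{Introduction and main results}

This paper asks whether the blowup of the electric field between two perfect conductors can actually take place when the conductors are free to move. We consider two rigid conductors in an insulating viscous fluid, as in an electrorheological suspension. We show that they collide in finite time, and we find the exact rates at which the gap closes and the field blows up.

The study of fields between closely spaced inclusions goes back to Babu\v ska et al.\ \cite{BASL}. For finite conductivities the field is bounded independently of the distance $\e$, by Li and Vogelius \cite{LV}. For perfect conductors in three dimensions the blowup rate is $(\e|\log\e|)^{-1}$, by Bao, Li and Yin \cite{BLY} and Lim and Yun \cite{LY}. Kang, Lim and Yun \cite{KLY} found the leading term for equal balls. Li, Wang and Xu \cite{LWX} did so for balls of different radii, and expressed its coefficient, the blowup factor $\Psi(r_1,r_2)$, by the digamma function. Convex inclusions are treated in \cite{LLY,Li}; see \cite{DY,Kang} for surveys.

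In all these works $\e$ is a parameter. In a suspension it is determined by the equations of motion, and one has to ask whether it ever vanishes. Without an electric field, a no-slip fluid is known to prevent contact for disks \cite{H}, for a ball and a plane wall \cite{HT1}, for spheres in $\R^3$ \cite{HS}, and for an ellipse in a channel \cite{BHPS}. This is the no-collision paradox. Collisions in a viscous incompressible fluid have been obtained by changing the setting, with rough surfaces \cite{GH}, slip conditions \cite{GHW}, a special grazing geometry \cite{HT2}, or a singular force designed for the purpose \cite{S}.

On the physical side, Lekner \cite{Lek} showed that two conducting spheres near contact attract with a force of order $\e^{-1}|\log\e|^{-2}$. The lubrication resistance has order $\e^{-1}$ times the speed \cite{Cox}. Balancing the two in the Stokes approximation predicts contact in finite time, and this prediction is used in computations of droplet collision rates \cite{PKR,TPPR,EH}. The mechanism is therefore not new. To our knowledge it has not been proved for the Navier--Stokes equations, even for balls. We prove it for all weak solutions, with fluid and solid inertia, general convex shapes, rotation and sliding.

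We now fix the notation. Let $D_1,D_2\subset\R^3$ be bounded convex domains with $C^\infty$ boundaries and positive principal curvatures. A \emph{configuration} $X$ is a pair of rigid motions placing them without overlap, and $\e=\e(X)\ge0$ is their distance. Let $x_0\in\partial D_2$ and $x_0+\e\n\in\partial D_1$ be the closest points, where $\n$ is the outer unit normal of $D_2$ at $x_0$. Write $x=x_0+y+z\n$ with $y\perp\n$. Near $x_0$ the boundary $\partial D_i$ is a graph $z=g_i(y)$, and
\[
\delta(y):=g_1(y)-g_2(y)=\e+\tfrac12Ay\cdot y+O(|y|^3),
\]
where $A=A(X)$ is positive definite on $\n^\perp$.

Given an entire harmonic function $H$ and charges $Q_1,Q_2\in\R$, the electric potential solves
\begin{equation}\label{pot}
\begin{cases}
\Delta u=0&\text{in }\R^3\setminus\overline{D_1\cup D_2},\\
u=C_i\ (\text{constant})&\text{on }\partial D_i,\ i=1,2,\\
-\int_{\partial D_i}\partial_\nu u\,dS=Q_i&\text{for }i=1,2,\\
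u-H\to0&\text{as }|x|\to\infty,
\end{cases}
\end{equation}
where $\nu$ points out of $D_i$. The problem in \cite{LWX} is the case $Q_1=Q_2=0$. With $\Gamma(x)=(4\pi|x|)^{-1}$, the charge density $\sigma=-\partial_\nu u$ minimizes
\[
\I(\sigma)=\frac12\iint\Gamma(x-x')\sigma(x)\sigma(x')\,dS\,dS'+\int H\sigma\,dS
\]
among densities with charges $Q_1,Q_2$. The minimum $U(X)$ is the electrostatic energy. The power of the electric forces on a velocity field $w$ is
\[
\F(w)=\frac12\sum_{i=1}^2\int_{\partial D_i}|\nabla u|^2\,w\cdot\nu\,dS .
\]
By Hadamard's classical formula, the derivative of $U$ is $-\F(w)$ when the surfaces move with velocity $w$. We put
\[
V=C_1-C_2,\qquad E=\max_{\partial D_1\cup\partial D_2}|\nabla u|.
\]

Let $u^0$ be the potential when the two bodies are connected. Thus $u^0$ takes one constant value on both boundaries, has total charge $Q_1+Q_2$, and satisfies $u^0-H\to0$. It is defined also when $\e=0$. The \emph{blowup factor} is
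\begin{equation}\label{defq}
q(X):=Q_1+\int_{\partial D_1}\partial_\nu u^0\,dS,
\end{equation}
the charge that would pass from $D_1$ to $D_2$ on connecting them.

The fluid fills the rest of $\R^3$ and has density $1$ and viscosity $\mu>0$. The bodies have constant densities $\rho_i>0$, and $\rho$ denotes the global density. A field is \emph{admissible} if it is divergence free in $\R^3$ and is a rigid velocity on each $D_i$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$. A \emph{weak solution} on $[0,T)$ with initial velocity $v_0$ consists of a locally Lipschitz path $X(t)$ with $\e(X(t))>0$, and an admissible field
\[
v\in L^\infty_{\rm loc}([0,T);L^2)\cap L^2_{\rm loc}([0,T);H^1)
\]
that agrees on $D_i(t)$ with the velocity of that body, such that the following two conditions hold. First, on every time interval and for every admissible, compactly supported field $w$ that is Lipschitz in $(t,x)$,
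\begin{equation}\label{weak}
\frac{d}{dt}\int\rho v\cdot w=\int\rho v\cdot(\partial_tw+v\cdot\nabla w)-\mu\int\nabla v:\nabla w+\F(w)
\end{equation}
in the sense of distributions, with initial value $\int\rho v_0\cdot w(0)$. Second, with $K=\frac12\int\rho|v|^2$ and $K_0=\frac12\int\rho|v_0|^2$,
\begin{equation}\label{energy}
K(t)+U(X(t))+\mu\int_0^t\|\nabla v\|^2\le K_0+U(X(0))\quad\text{for a.e. }t.
\end{equation}
Identity \eqref{weak} is the usual form of the Navier--Stokes equations, the no-slip condition and Newton's laws.

By definition a weak solution is free of contact on $[0,T)$. The standard construction, outlined in the Appendix, gives solutions that last as long as the bodies stay apart and bounded. An upper bound for $T$ valid for all weak solutions is therefore an upper bound for the collision time.

\begin{theorem}\label{thm1}
Let $X_*$ be a configuration with $\e(X_*)=0$ and $q:=q(X_*)\ne0$, and let $A=A(X_*)$.
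\begin{enumerate}[(i)]
\item For every $M>0$ there are a neighborhood $\mathcal U$ of $X_*$ and a constant $C$ with the following property. Every weak solution on $[0,T)$ with $X(0)\in\mathcal U$ and $K_0\le M$ stays in a compact set on which the blowup factor does not vanish, and
\[
T\le C\,\e(0)\,|\log\e(0)|^2 .
\]
\item Every weak solution with $X(t)\to X_*$ as $t\uparrow T<\infty$ satisfies
\begin{align}
\e(t)&=(1+o(1))\,\frac{q^2\,\tr A\,\det A}{48\pi^2\mu}\,\frac{T-t}{|\log(T-t)|^2},\label{lawe}\\
E(t)&=(1+o(1))\,\frac{24\pi\mu}{|q|\,\tr A\,\sqrt{\det A}}\,\frac{|\log(T-t)|}{T-t}.\label{lawE}
\end{align}
\end{enumerate}
\end{theorem}

The next theorem requires no smallness of the initial distance. Let $U_\infty$ be the sum of the electrostatic energies of the two bodies, each taken alone. In the three cases below it does not depend on their positions.

\begin{theorem}\label{thm2}
Assume one of the following.
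\begin{enumerate}[(a)]
\item $H=0$ and $Q_1=-Q_2\neq0$.
\item $H=0$, and $D_1,D_2$ are balls of arbitrary radii and charges.
\item $H=\mathbf e\cdot x$ with $\mathbf e\neq0$, and $D_1,D_2$ are neutral balls of arbitrary radii.
\end{enumerate}
For every $\eta>0$ there is $T_\eta<\infty$ such that every weak solution on $[0,T)$ with
\begin{equation}\label{neg}
K_0+U(X(0))\le U_\infty-\eta
\end{equation}
has $T\le T_\eta$. If it ends in contact, the blowup factor at contact is nonzero, so \eqref{lawe} and \eqref{lawE} hold.

Condition \eqref{neg} holds with some $\eta>0$ for a release from rest at any distance in the following situations: always in case (a); in case (b) if $Q_1Q_2<0$; and in case (c) if the angle $\theta$ between $\mathbf e$ and the line of centers satisfies $3\cos^2\theta>1$.
\end{theorem}

The proof also shows that there is no contact without blowup.

\begin{theorem}\label{thm3}
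Consider a weak solution on $[0,T)$, $T<\infty$, with $X$ bounded. Then $\e(t)\to0$ as $t\uparrow T$ if and only if $\int_0^T\e E^2\,dt=\infty$.
\end{theorem}

\begin{remark}
The constants in \eqref{lawe} and \eqref{lawE} do not involve the densities, and they depend on the initial data only through $X_*$. The blowup factor enters \eqref{lawE} in the denominator, because a larger factor closes the gap faster. It drops out of the combination
\[
(T-t)\,\e(t)E(t)^2\longrightarrow\frac{12\mu}{\tr A}.
\]
We do not determine the rate of a contact with $q=0$. The model does not include dielectric breakdown, and we do not continue solutions after contact.
\end{remark}

\begin{example}\label{ex}
Let the bodies be neutral balls and $r_*=r_1r_2/(r_1+r_2)$, so that $A=r_*^{-1}I$. By \cite[Proposition 2.4]{LWX}, $V=(2\Psi+o(1))/|\log\e|$ as $\e\to0$. Comparison with \eqref{V} below gives $q=4\pi r_*\Psi$. Hence
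\[
\e(t)\sim\frac{2\Psi^2}{3\mu r_*}\,\frac{T-t}{|\log(T-t)|^2},\qquad
E(t)\sim\frac{3\mu r_*}{|\Psi|}\,\frac{|\log(T-t)|}{T-t}.
\]
For $H=\mathbf e\cdot x$, \cite[Example 1.3]{LWX} gives
\begin{equation}\label{Psi}
\Psi=(\mathbf e\cdot\n)\,r_*\Big(\frac{\pi^2}{6}+\frac{\psi(\alpha)\psi'(1-\alpha)+\psi(1-\alpha)\psi'(\alpha)}{\psi(\alpha)+\psi(1-\alpha)}\Big),\quad\alpha=\frac{r_1}{r_1+r_2},
\end{equation}
where $\psi$ is the digamma function plus Euler's constant. The bracket is positive.
\end{example}

\begin{example}
In case (a) of Theorem \ref{thm2} we have $u^0=0$, so $q=Q_1$ for all shapes. Thus two smooth strictly convex conductors with charges $\pm Q$, released from rest in any position, collide in finite time according to \eqref{lawe} with $q^2=Q^2$.
\end{example}

The paper is organized as follows. In Section \ref{s2} we reduce Theorems \ref{thm1} and \ref{thm3} to three propositions. They give the asymptotics of the electric force, a differential identity for the gap, and the convergence of the momentum that appears in this identity. They are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}. Section \ref{s6} proves Theorem \ref{thm2}.

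\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{s2}

Let $X$ range over a compact set $\K$ of configurations. Constants may depend on $\K$, the bodies, $H$, $Q_i$, $\mu$ and $\rho_i$, but not on $\e$. Unless stated otherwise, $0<\e\le\e_0$ with $\e_0$ small, and
\[
L=|\log\e|.
\]

The Minkowski difference $D_1-D_2$ is smooth with positive curvatures, and $\e\n$ is the point of its closure nearest to the origin. Hence $\e,\n,x_0,A$ and the graphs $g_i$ depend smoothly on $X$, up to $\e=0$. If the bodies move with rigid velocities $R_1,R_2$, then
\begin{equation}\label{edot}
\dot\e=(R_1-R_2)(x_0)\cdot\n .
\end{equation}
By Sobolev's inequality and the equivalence of norms on rigid fields, a weak solution satisfies
\begin{equation}\label{Xdot}
|\dot X|\le C\min\{\|v\|,\|\nabla v\|\}.
\end{equation}

Fix a small $r_0>0$, and set
\[
\G_r=\{|y|<r,\ g_2(y)<z<g_1(y)\},\qquad\G=\G_{r_0},\qquad s=\frac{z-g_2(y)}{\delta(y)}.
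\]
In $\G_{4r_0}$ we have $\delta\simeq\e+|y|^2$, $|z|\le\delta$ and $|\nabla g_i|\le C\delta^{1/2}$. Consequently, for $k,l\le2$,
\begin{equation}\label{sder}
|\nabla_y^k\partial_z^ls|\le C\delta^{-k/2-l},\qquad|\partial_X\nabla^ks|\le C\delta^{-k-1},
\end{equation}
where $\partial_X$ is taken at fixed $x$.

Write $\delta=\delta_0+P_3(y)+O(|y|^4)$, where $\delta_0=\e+\frac12Ay\cdot y$ and $P_3$ is a cubic form. Then
\[
\delta^{-1}=\delta_0^{-1}+O(\delta^{-1/2}),\qquad\delta^{-2}=\delta_0^{-2}-2P_3\delta_0^{-3}+O(\delta^{-1}).
\]
Let $\chi(y)$ be bounded, radial, zero for $|y|>r_0$, and equal to $1$ for $|y|<r_0/2$. Odd terms integrate to zero, so
\begin{equation}\label{ints}
\int\frac{\chi\,dy}{\delta}=\frac{2\pi L}{\sqrt{\det A}}+O(1),\quad
\int\frac{\chi\,dy}{\delta^2}=\frac{2\pi}{\e\sqrt{\det A}}+O(L),\quad
\int\frac{\chi\,y\,dy}{\delta^2}=O(L).
\end{equation}
Also $\int_{|y|<r_0}\delta^{-1/2}dy\le C$ and $\int_{|y|<r_0}\delta^{-3/2}dy\le C\e^{-1/2}$.

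Let $U^0(X)=\I(-\partial_\nu u^0)$. Denote the attraction between the bodies by
\[
F=-\frac12\int_{\partial D_1}|\nabla u|^2\,\nu\cdot\n\,dS .
\]

\begin{prop}\label{p1}
The functions $q$ and $U^0$ are continuous on the set of all configurations, including the touching ones. We have $U^0\le U$, and $U$ is bounded on bounded sets. For $0<\e\le\e_0$,
\begin{equation}\label{V}
V\Big(\frac{2\pi L}{\sqrt{\det A}}+O(1)\Big)=q .
\end{equation}
Moreover, $|\nabla u|=|V|/\delta+O(1)$ on the two faces of $\G$, and $|\nabla u|\le C$ on the rest of $\partial D_1\cup\partial D_2$. Finally,
\begin{equation}\label{EF}
E=\frac{|V|}{\e}+O(1),\qquad F=\frac{\pi V^2}{\e\sqrt{\det A}}+O(1),\qquad\int|\sigma|\,dS\le C.
\end{equation}
\end{prop}

For a fixed pair of bodies approaching along a line, asymptotics of this kind are in \cite{LLY,Li}. We include a short proof because we need uniformity in $X$.

\begin{prop}\label{p2}
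Consider a weak solution on a time interval where $X\in\K$ and $\e\le\e_0$. There is a locally absolutely continuous function $m(t)$, defined in \eqref{defm}, with $|m|\le C\|v\|$ a.e., such that
\begin{equation}\label{gap}
\frac{d}{dt}\big(\mu\log\e+m\big)=-\frac{\tr A}{12}\,\frac{V^2}{\e}+\mathcal R,\qquad
|\mathcal R|\le C\big(\|\nabla v\|^2+L\|\nabla v\|+1\big).
\end{equation}
Moreover,
\begin{equation}\label{star}
|\dot\e|\le C\e^{1/2}\|\nabla v\|.
\end{equation}
\end{prop}

Inequality \eqref{star} is of the type found by Starovoitov \cite{S}. The bound on $m$ is enough to find the order of $\e(t)$, but not the constant: a bounded oscillation of $m$ changes $\e$ by a bounded factor. The next proposition excludes such oscillations.

\begin{prop}\label{p3}
Suppose that a weak solution satisfies $X(t)\to X_*$ as $t\uparrow T<\infty$, and that $\e(t)\simeq(T-t)|\log(T-t)|^{-2}$ near $T$. Then $m(t)$ has a limit as $t\uparrow T$.
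\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
\textbf{Step 1. A monotone quantity.} Let $\K$ be a compact neighborhood of $X_*$ on which $\e\le\e_0$ and $|q|\geq|q(X_*)|/2$. Consider an interval $[t_0,t_1)$ on which $X\in\K$ and
\begin{equation}\label{M}
\operatorname*{ess\,sup}_{[t_0,t_1)}\|v\|^2+\int_{t_0}^{t_1}\|\nabla v\|^2\le M' .
\end{equation}
In this proof the constants also depend on $M'$. By \eqref{V},
\[
\frac{\tr A}{12\mu}V^2=\frac{\kappa(X)+O(L^{-1})}{L^2},\qquad\kappa(X):=\frac{q^2\tr A\det A}{48\pi^2\mu}.
\]
Split $\mathcal R/\mu=\mathcal R_1+\mathcal R_2$, with $|\mathcal R_1|\le C\|\nabla v\|^2$ and $|\mathcal R_2|\le CL^2$, and define
\[
Z(t)=\e(t)\exp\Big(\frac{m(t)}\mu-\int_{t_0}^t\mathcal R_1\Big).
\]
By \eqref{M} we have $C^{-1}\le Z/\e\le C$, and by \eqref{gap},
\begin{equation}\label{Z}
\dot Z=-\frac Z\e\,\frac{\kappa(X)+O(L^{-1})}{L^2}.
\end{equation}
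Shrink $\K$, which does not increase the constants, so that $L$ is large on $\K$. Then $|\log Z|\simeq L$, and
\begin{equation}\label{Z2}
C^{-1}\le-\frac{d}{dt}\big(Z|\log Z|^2\big)\le C .
\end{equation}
Since $Z>0$, it follows that $t_1-t_0\le C\e(t_0)|\log\e(t_0)|^2$.

\textbf{Step 2. Proof of (i).} Suppose that \eqref{M} holds on every interval $[t_0,t_1)$ on which $X\in\K$. By \eqref{Xdot}, a path that starts close to $X_*$ needs a time at least $c>0$ to leave $\K$. Choose $\mathcal U$ so small that this applies to starting points in $\mathcal U$, and that $C\e|\log\e|^2<c$ on $\mathcal U$. By Step 1, the solution then never leaves $\K$, and
\begin{equation}\label{capture}
X(t_0)\in\mathcal U\quad\Longrightarrow\quad T-t_0\le C\e(t_0)|\log\e(t_0)|^2 .
\end{equation}
For $t_0=0$, the bound \eqref{M} follows from \eqref{energy}, $K_0\le M$ and the boundedness of $U$. This proves (i).

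\textbf{Step 3. Proof of (ii).} The path $X$ is bounded on $[0,T)$, so \eqref{M} holds on $[0,T)$ for some $M'$. Step 1 applies on $[t_0,T)$ for $t_0$ near $T$, and $Z(t)\to0$. Integrating \eqref{Z2} gives $Z|\log Z|^2\simeq T-t$. Therefore
\[
\e(t)\simeq(T-t)|\log(T-t)|^{-2},\qquad L=(1+o(1))|\log(T-t)|.
\]
By Proposition \ref{p3} and the integrability of $\mathcal R_1$, the ratio $Z/\e$ tends to some $c_*>0$. Now \eqref{Z} reads
\[
\dot Z=-\big(c_*\kappa(X_*)+o(1)\big)|\log(T-t)|^{-2}.
\]
Integrating over $(t,T)$ and dividing by $Z/\e$ gives \eqref{lawe}. By \eqref{V} and \eqref{EF},
\[
E=(1+o(1))\frac{|q|\sqrt{\det A}}{2\pi\e L},
\]
and \eqref{lawE} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
By \eqref{energy}, the bound \eqref{M} holds on $[0,T)$, so $X(t)$ has a limit at $T$. If the limit of $\e$ is positive, then $E$ is bounded and the integral is finite.

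Suppose that $\e\to0$ and that the integral is finite. By \eqref{EF}, $V^2/\e$ is integrable near $T$. Then \eqref{gap} gives $L(t)\le C+C\int_{t_0}^tL\|\nabla v\|$ for $t_0$ near $T$. Gronwall's inequality shows that $L$ is bounded, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{p1}}\label{s3}

We split the potential into a part with equal boundary values and a multiple of a singular function, as in \cite{BLY,KLY,LWX}. The charge of a potential on $\partial D_i$ means the integral of minus its normal derivative.

\noindent\textbf{Step 1. The connected problem.} Here $\e=0$ is allowed. Let $D=\overline{D_1\cup D_2}$. Let $p$ and $G$ be harmonic outside $D$, with
\[
p=1,\quad G=0\quad\text{on }\partial D,\qquad p\to0,\quad G-H\to0\quad\text{at infinity}.
\]
By the maximum principle, $p$ and $G-H$ are bounded and are $O(|x|^{-1})$, uniformly in $X\in\K$. Each point of $\partial D$ lies on the boundary of a ball of fixed radius contained in $D$. The standard barrier therefore gives $|1-p|+|G|\le C\dist(x,D)$ near $D$. By the interior gradient estimate,
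\begin{equation}\label{pG}
|\nabla p|+|\nabla G|\le C\quad\text{near }D .
\end{equation}

Let $X_k\to X$. By \eqref{pG}, the uniform decay and uniqueness for the Dirichlet problem, the corresponding functions converge to those of $X$. By Schauder estimates, their gradients converge up to the boundary, except possibly at a contact point. Thus the charge densities of $p$ and $G$, pulled back to the reference surfaces, converge boundedly almost everywhere.

The total charge of $p$ is at least the capacity of $D_1$. Hence $u^0=G+cp$ with $c$ continuous in $X$. It follows that $|\nabla u^0|\le C$ near $D$, and that $q$ and $U^0$ are continuous. The density $-\partial_\nu u^0$ minimizes $\I$ when only the total charge is prescribed, so $U^0\le U$. Using a constant density on each surface as a competitor gives $U\le C$.

\noindent\textbf{Step 2. The singular function.} Let $\omega$ be harmonic outside $D$, with $\omega=1$ on $\partial D_1$, $\omega=0$ on $\partial D_2$, and $\omega\to0$ at infinity. Then $0\le\omega\le p$. By Schauder estimates, $|\nabla\omega|\le C$ outside $\G$.

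In $\G_{2r_0}$, \eqref{sder} gives $|\Delta s|\le C/\delta$. The function $b=\delta\,(1+s(1-s))$ satisfies
\[
\Delta b=-2/\delta+O(1)\le-1/\delta
\]
if $r_0$ and $\e_0$ are small, and $b\ge c$ on $|y|=2r_0$. Since $\omega-s$ vanishes on both faces, the maximum principle gives $|\omega-s|\le Cb\le C\delta$. Now apply the $W^{2,4}$ estimate to $\omega-s$ on a piece of the gap of size $\delta$, rescaled to unit size. This yields
\[
|\nabla(\omega-s)|\le C(\delta^{-1}\cdot\delta+\delta\cdot\delta^{-1})\le C\quad\text{in }\overline\G .
\]
Also $|\nabla s|=\delta^{-1}+O(1)$ in $\overline\G$. By \eqref{ints}, the charge of $\omega$ on $\partial D_1$ is $2\pi L/\sqrt{\det A}+O(1)$.

\noindent\textbf{Step 3. Conclusion.} Since $0\le\omega\le p$, there is $\beta\in[0,1]$ such that $\omega-\beta p$ has total charge zero. By uniqueness,
\[
u=u^0+V(\omega-\beta p).
\]
Taking the charge on $\partial D_1$ and using \eqref{defq} and \eqref{pG} gives \eqref{V}. In particular $|V|\le C/L$. The pointwise bounds follow, and so do the statements on $E$ and $\int|\sigma|$. On the upper face of $\G$ we have $-\nu\cdot\n\,dS=dy$. Thus
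\[
F=\frac12\int_{|y|<r_0}\Big(\frac{|V|}\delta+O(1)\Big)^2dy+O(1)=\frac{\pi V^2}{\e\sqrt{\det A}}+O(1)
\]
by \eqref{ints}. \qed

\section{Proof of Proposition \ref{p2}}\label{s4}

We test \eqref{weak} with a field that separates the bodies. This method comes from \cite{H,HT1,GH}. The profile of the field is that of lubrication theory for general surfaces \cite{Cox,HK}.

\subsection{Test fields}

Choose a compactly supported $C^{1,1}$ function $\Theta=\Theta(x;X)$ with
\[
\Theta=1\ \text{ on }D_1,\qquad\Theta=0\ \text{ on }D_2,\qquad\Theta=3s^2-2s^3\ \text{ in }\G_{2r_0},
\]
and with $\nabla\Theta$, $\nabla^2\Theta$, $\partial_X\Theta$ and $\partial_X\nabla\Theta$ bounded outside $\G$. To obtain it, use the three displayed formulas in a cylinder around $x_0$. Outside the cylinder, use a cutoff that is rigidly attached to $D_1$ and supported close to it. Join the two by a smooth cutoff in $(|y|,z)$.

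Given a vector field $\mathbf a$ whose curl is a rigid velocity, the field $\curl(\Theta\mathbf a)$ is admissible. It equals $\curl\mathbf a$ on $D_1$ and $0$ on $D_2$. Take $\mathbf a=\n\times J$, where $J=Ay/\tr A$. Since $\dv J=1$, we get
\[
w:=\curl(\Theta\,\n\times J)=\n\,\dv_y(\Theta J)-J\,\partial_z\Theta ,
\]
and $w=\n$ on $D_1$. We denote components orthogonal to $\n$ by a prime. In $\G$,
\begin{equation}\label{wz}
\partial_zw'=\frac{(12s-6)J}{\delta^2},\qquad\partial_z^2w'=\frac{12J}{\delta^3}.
\end{equation}
By \eqref{sder} and $|J|\le C\delta^{1/2}$, all the other entries of $\nabla w$ are $O(\delta^{-1})$, and
\begin{equation}\label{wb}
|w|\le C\delta^{-1/2},\qquad|\nabla w|+|\partial_Xw|\le C\delta^{-3/2}\quad\text{in }\G .
\end{equation}
Outside $\G$ these quantities are bounded. In particular,
\begin{equation}\label{wn}
\|w\|_{L^3}+\|w\|\le C,\qquad\|\nabla w\|\le C\e^{-1/2}.
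\end{equation}

Let $R_i$ be the rigid velocity of $D_i$, and put $\tilde v=v-R_2$ and $R=R_1-R_2$. Then $\tilde v=0$ on the lower face of $\G$ and $\tilde v=R$ on the upper face. By \eqref{Xdot}, $\|\nabla\tilde v\|_{L^2(\G)}\le C\|\nabla v\|$. On vertical segments,
\begin{equation}\label{poin}
\int_{g_2}^{g_1}|\tilde v|^2dz\le\delta^2\int_{g_2}^{g_1}|\partial_z\tilde v|^2dz .
\end{equation}

\subsection{The inertial term}

\begin{lemma}\label{l1}
Let $\varphi=\varphi(x;X)$ be supported in a fixed ball. Suppose that $|\nabla\varphi|+|\partial_X\varphi|$ is at most $C\delta^{-3/2}$ in $\G$ and at most $C$ elsewhere. Then
\[
\Big|\int\rho v\cdot(\partial_t\varphi+v\cdot\nabla\varphi)\Big|\le C\|\nabla v\|^2 .
\]
\end{lemma}

\begin{proof}
The integrand is at most $C(|v|^2+|\dot X|^2)(|\nabla\varphi|+|\partial_X\varphi|)$. Outside $\G$ use Sobolev's inequality and \eqref{Xdot}. In $\G$ we have $|v|\le|\tilde v|+C|\dot X|$. By \eqref{poin}, the integral over $\G$ is at most
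\[
C\int_\G\delta^{1/2}|\partial_z\tilde v|^2+C|\dot X|^2\int_{|y|<r_0}\delta^{-1/2}dy\le C\|\nabla v\|^2 .\qedhere
\]
\end{proof}

\subsection{The viscous term}

\begin{lemma}\label{l2}
With $\gamma=12\pi/(\tr A\sqrt{\det A})$,
\[
\int\nabla v:\nabla w=\gamma\,\frac{\dot\e}{\e}+O\big(L\|\nabla v\|\big).
\]
\end{lemma}

\begin{proof}
We write $\approx$ for equality up to $O(L\|\nabla v\|)$. Let $\chi$ be as in \eqref{ints}, smooth, and compactly supported in $|y|<r_0$.

The entries of $\nabla w$ of size $O(\delta^{-1})$ have norm $O(L^{1/2})$ in $L^2(\G)$. Also $\int_\G|\partial_zw'|\le C$, which allows us to replace $v$ by $\tilde v$. Hence
\[
\int\nabla v:\nabla w\approx\int_\G\chi\,\partial_z\tilde v'\cdot\partial_zw' .
\]
Introduce the flux $\Phi(y)=\int_{g_2}^{g_1}\tilde v'\,dz$. Integrating by parts in $z$ and using \eqref{wz}, the right-hand side becomes
\[
6\int\chi\,\delta^{-2}J\cdot R'\big|_{z=g_1}dy-12\int\chi\,\delta^{-3}J\cdot\Phi\,dy=:I_1+I_2 .
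\]

On the upper face, $R'=R'(x_0)+O(\delta^{1/2}|\dot X|)$. Since $J$ is linear in $y$, the first and third formulas in \eqref{ints} give $I_1\approx0$.

For $I_2$, use $Ay=\nabla\delta+O(|y|^2)$ to write
\[
-12\,\delta^{-3}J=\frac6{\tr A}\nabla(\delta^{-2})+O(\delta^{-2}).
\]
By \eqref{poin}, $|\Phi|\le\delta^{3/2}\big(\int|\partial_z\tilde v|^2dz\big)^{1/2}$. Therefore $\int_{|y|<r_0}\delta^{-2}|\Phi|\,dy\le CL^{1/2}\|\nabla v\|$. An integration by parts in $y$ gives
\[
I_2\approx-\frac6{\tr A}\int\chi\,\delta^{-2}\dv\Phi\,dy .
\]
Because $\dv\tilde v=0$, and by \eqref{edot},
\[
-\dv\Phi=\big(R\cdot\n-R'\cdot\nabla g_1\big)\big|_{z=g_1}=\dot\e+\mathbf b\cdot y+O(\delta|\dot X|),
\]
where $\mathbf b$ does not depend on $y$ and $|\mathbf b|\le C|\dot X|$. The three formulas in \eqref{ints} now give
\[
I_2\approx\frac{6}{\tr A}\,\frac{2\pi}{\sqrt{\det A}}\,\frac{\dot\e}{\e}.\qedhere
\]
\end{proof}

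\begin{proof}[\bf Proof of Proposition \ref{p2}]
Lemma \ref{l2} and \eqref{wn} give \eqref{star}. The coefficient $\gamma$ is a smooth positive function of $X$, so Lemma \ref{l1} applies to $w/\gamma$. By \eqref{weak}, the function
\begin{equation}\label{defm}
m(t)=\frac1\gamma\int\rho v\cdot w
\end{equation}
has a locally absolutely continuous representative, which we use. By \eqref{wn}, $|m|\le C\|v\|$. By \eqref{EF},
\[
\F(w/\gamma)=-\frac F\gamma=-\frac{\tr A}{12}\frac{V^2}\e+O(1).
\]
Inserting this and Lemmas \ref{l1} and \ref{l2} into \eqref{weak} gives \eqref{gap}.
\end{proof}

\section{Proof of Proposition \ref{p3}}\label{s5}

A weak solution need not be strongly continuous at $T$, and we have no information that the bodies stop sliding. We first show that the momenta of all motions that do not separate the bodies converge. These momenta determine the weak limit of $v$ along times at which $\dot\e$ is small. We then show that every time near $T$ is close enough to such a time.

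As before, \eqref{M} holds on $[0,T)$. By hypothesis, $L$ and $\e^{-1/2}$ are integrable near $T$, and $\e(t)=o(T-t)$. Let $\rho_*$ be the density and $\mathcal O$ the fluid domain of the configuration $X_*$.

\noindent\textbf{Step 1. Momenta that converge.} Let $P_1,P_2$ be fixed rigid velocity fields such that
\begin{equation}\label{tang}
(P_1-P_2)(x_0)\cdot\n=0\quad\text{in the configuration }X_* .
\end{equation}
For $X$ near $X_*$, write $P_1-P_2=\boldsymbol\xi+\boldsymbol\Omega\times(x-x_0)$, and set
\[
\mathbf a=z\,\boldsymbol\xi\times\n-\tfrac12|x-x_0|^2\boldsymbol\Omega,\qquad\text{so that}\qquad\curl\mathbf a=\boldsymbol\xi'+\boldsymbol\Omega\times(x-x_0).
\]
Let $\varphi_2$ be a fixed smooth, compactly supported, divergence-free field equal to $P_2$ on a large ball, and put
\[
\varphi=\curl(\Theta\mathbf a)+\varphi_2 .
\]
This field is admissible, and at $X_*$ it equals $P_i$ on $D_i$. In $\G$ we have $|\mathbf a|\le C\delta$. Hence $|\varphi|\le C$ and $|\nabla\varphi|+|\partial_X\varphi|\le C/\delta$ there, and $\|\nabla\varphi\|\le CL^{1/2}$.

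On the upper face of $\G$ we have $|\curl\mathbf a\cdot\nu|\le C\delta^{1/2}$. By Proposition \ref{p1},
\[
|\F(\curl(\Theta\mathbf a))|\le C+C\int_{|y|<r_0}\delta^{-3/2}dy\le C\e^{-1/2}.
\]
The Coulomb part of $\I$ is invariant under a common rigid motion of the two bodies. Thus $\F(\varphi_2)=-\int\sigma\,P_2\cdot\nabla H\,dS$, which is bounded by \eqref{EF}. Now \eqref{weak} and Lemma \ref{l1} give
\[
\Big|\frac d{dt}\int\rho v\cdot\varphi\Big|\le C\big(\|\nabla v\|^2+L+\e^{-1/2}\big).
\]
The right-hand side is integrable, so $\int\rho v\cdot\varphi$ has an essential limit at $T$. The same is true for each fixed divergence-free $\varphi\in C_c^\infty(\mathcal O)$, which is admissible for $t$ near $T$.

We use a basis of the pairs \eqref{tang} and a countable $L^2$-dense set of fields of the second kind. Then all these limits, as well as \eqref{edot}, \eqref{M} and \eqref{defm}, are valid along one set $\mathcal T$ of times of full measure.

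\noindent\textbf{Step 2. Limits along slow times.} We claim that there is $m_*\in\R$ such that
\begin{equation}\label{slow}
t_k\in\mathcal T,\quad t_k\to T,\quad\dot\e(t_k)\to0\qquad\Longrightarrow\qquad m(t_k)\to m_* .
\end{equation}

Along a subsequence, $v(t_k)$ converges weakly in $L^2$ to a field that is admissible for $X_*$. By \eqref{edot}, its rigid velocities satisfy \eqref{tang}. The fields $\rho\varphi$ and $\rho w/\gamma$ converge almost everywhere to their values at $X_*$. They are bounded in $L^3$ and have bounded support, so they converge in $L^2$. It is therefore enough to show that the weak limit does not depend on the sequence.

Let $f$ be the difference of two such limits. By Step 1, $\int\rho_*f\cdot\varphi=0$ for all the fields $\varphi$ considered there, evaluated at $X_*$. Those of the second kind give, by de Rham's theorem, $f=\nabla\Pi$ in $\mathcal O$. We normalize $\Pi$ to lie in $L^6$ near infinity. Choose $\varphi$ of the first kind with the same rigid velocities as $f$. Then $g=f-\varphi\in L^2$ is divergence free in $\R^3$ and vanishes on both bodies, and
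\[
\int\rho_*|f|^2=\int\rho_*f\cdot g=\int_{\mathcal O}\nabla\Pi\cdot g .
\]

Let $\Pi_j=\max\{-j,\min\{\Pi,j\}\}$. Let $\zeta_r$ be a standard cutoff that equals $1$ for $2r<|x-x_0|<1/r$ and vanishes for $|x-x_0|<r$ and for $|x-x_0|>2/r$. The boundary of $\mathcal O$ is smooth away from $x_0$, so $\zeta_r\Pi_j$ extends to a compactly supported function in $H^1(\R^3)$. Hence
\[
\int_{\mathcal O}\nabla(\zeta_r\Pi_j)\cdot g=0 .
\]
Moreover,
\[
\|\Pi_j\nabla\zeta_r\|_{L^2(\mathcal O)}\le Cjr^{1/2}+C\|\Pi\|_{L^6(|x-x_0|>1/r)}\to0\quad\text{as }r\to0 .
\]
Letting $r\to0$ and then $j\to\infty$ gives $\int_{\mathcal O}\nabla\Pi\cdot g=0$. Thus $f=0$, which proves \eqref{slow}.

\noindent\textbf{Step 3. Arbitrary times.} Put $\lambda(t)=\int_t^T\|\nabla v\|^2$, which tends to $0$. For $t$ near $T$, the interval $I_t=[t,t+\e(t)]$ is contained in $[t,T)$. By \eqref{star},
\[
\big|\sqrt{\e(\tau)}-\sqrt{\e(t)}\big|\le C\sqrt{\e(t)\lambda(t)}\quad\text{for }\tau\in I_t .
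\]
So $\e(\tau)/\e(t)\to1$ uniformly for $\tau\in I_t$. Using \eqref{star} again, the mean of $\dot\e^2$ over $I_t$ is at most $C\lambda(t)$. We can therefore choose $\tau_t\in I_t\cap\mathcal T$ with $\dot\e(\tau_t)\to0$. By \eqref{slow}, $m(\tau_t)\to m_*$.

Finally, integrate \eqref{gap} over $[t,\tau_t]$ and use $|V|\le C/L$:
\[
|m(\tau_t)-m(t)|\le\mu\Big|\log\frac{\e(\tau_t)}{\e(t)}\Big|+C\big(L(t)^{-2}+\lambda(t)+\e(t)L(t)^2\big)\to0 .
\]
Hence $m(t)\to m_*$. \qed

\section{Proof of Theorem \ref{thm2}}\label{s6}

In this section $\e$ need not be small. In all three cases the problem is invariant under translations, and we consider configurations modulo translations. If $\sigma_i$ is the restriction of $\sigma$ to $\partial D_i$, then
\begin{equation}\label{split}
\I(\sigma)=\I(\sigma_1)+\I(\sigma_2)+W,\qquad W=\iint\Gamma(x-x')\sigma_1(x)\sigma_2(x')\,dS\,dS' .
\end{equation}
If $\sigma_i$ has charge $Q_i$, then $\I(\sigma_1)+\I(\sigma_2)\ge U_\infty$.

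As $\e\to\infty$, $|W|$ is at most $o(1)$ times the sum of the Coulomb self-energies of $\sigma_1$ and $\sigma_2$. Hence $U\to U_\infty$. Consequently the closure $\K$ of the set $\{\e>0,\ U\le U_\infty-\eta\}$ is compact. By \eqref{energy} and \eqref{neg}, the solution stays in $\K$, and \eqref{M} holds on $[0,T)$ with $M'$ depending only on $\eta$ and the fixed data.

\begin{lemma}\label{l3}
The blowup factor is nonzero at every touching configuration in $\K$.
\end{lemma}

\begin{proof}
In case (a), $q=Q_1\ne0$. In the other cases, suppose that $q=0$ at a touching $X\in\K$. Proposition \ref{p1} gives $U^0(X)\le U_\infty-\eta$. The density $\sigma=-\partial_\nu u^0$ has charges $Q_1$ and $Q_2$. By \eqref{split}, we reach a contradiction once we show that $W\ge0$ for this density.

In case (b), $u^0$ is a multiple of $p$. So $\sigma$ has one sign and $W\ge0$.

In case (c), Example \ref{ex} shows that $q=0$ forces $\mathbf e\perp\n$. Normalize $H=\mathbf e\cdot(x-x_0)$, and let $x\mapsto\bar x$ be the reflection in the plane $\{H=0\}$. Both balls are symmetric under it, so $u^0$ is odd and vanishes on the balls. By the maximum principle, $u^0\ge0$ in $\{H>0\}$. Thus $\sigma$ is odd and $\sigma\le0$ in $\{H>0\}$. It follows that
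\[
W=2\iint_{H(x)>0,\ H(x')>0}\big(\Gamma(x-x')-\Gamma(x-\bar x')\big)\sigma_1(x)\sigma_2(x')\,dS\,dS'\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l4}
For every $\e_*>0$ there is $c>0$ such that $F\ge c$ on $\K\cap\{\e\ge\e_*\}$.
\end{lemma}

\begin{proof}
Recall that $F$ is the derivative of $U$ under translation of $D_1$ in the direction $\n$.

\emph{Case (a).} Say $Q_1>0$. The total charge is zero, so $u$ has mean zero on large spheres and takes both signs. Its positive maximum and negative minimum are attained on different bodies. By Hopf's lemma, $\sigma_1>0$ and $\sigma_2<0$. Differentiating \eqref{split} gives
\[
F=-\iint\frac{(x-x')\cdot\n}{4\pi|x-x'|^3}\,\sigma_1(x)\sigma_2(x')\,dS\,dS' .
\]
Convexity gives $(x-x')\cdot\n\ge\e_*$, and $|x-x'|$ is bounded on $\K$. The claim follows.

For balls with centers $c_i$ and radii $r_i$ we use a virial argument. Let $d=|c_1-c_2|$. Then $F=\partial_dU$, and Hadamard's formula gives $\partial_{r_i}U=-\frac12\int_{\partial D_i}\sigma^2dS$.

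\emph{Case (b).} Here $U$ is homogeneous of degree $-1$ in $(d,r_1,r_2)$. By Euler's identity and the Cauchy--Schwarz inequality,
\[
d\,F=-U+\sum_i\frac{r_i}2\int_{\partial D_i}\sigma^2dS\ge-U+\sum_i\frac{Q_i^2}{8\pi r_i}=U_\infty-U\ge\eta .
\]

\emph{Case (c).} Let $\mathbf p_i=\int_{\partial D_i}\sigma\,(x-c_i)\,dS$. Then
\[
U=\frac12\int H\sigma\,dS=\frac12\sum_i\mathbf e\cdot\mathbf p_i,\qquad U_\infty=-2\pi|\mathbf e|^2\sum_ir_i^3 .
\]
Bessel's inequality and $|\mathbf p_i+4\pi r_i^3\mathbf e|^2\ge0$ give
\[
\frac{r_i}2\int_{\partial D_i}\sigma^2dS\ge\frac{3|\mathbf p_i|^2}{8\pi r_i^3}\ge-3\,\mathbf e\cdot\mathbf p_i-6\pi r_i^3|\mathbf e|^2 .
\]
For fixed $\n$, the energy $U$ is homogeneous of degree $3$ in $(d,r_1,r_2)$. Hence
\[
d\,F=3U+\sum_i\frac{r_i}2\int_{\partial D_i}\sigma^2dS\ge3U-6U+3U_\infty\ge3\eta .
\]
Since $d$ is bounded on $\K$, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
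By Lemma \ref{l3}, the implication \eqref{capture} applies near each touching configuration in $\K$. By compactness, there are $\e_*>0$ and $\tau<\infty$ such that $\e(t_0)<\e_*$ implies $T\le t_0+\tau$.

Suppose that $\e\ge\e_*$ on $[0,t]$. Let $\Theta_*$ be a smooth cutoff rigidly attached to $D_1$, equal to $1$ on $D_1$ and supported within distance $\e_*/2$ of it. Test \eqref{weak} with
\[
w_*=\curl\big(\tfrac12\Theta_*\,\n\times(x-x_0)\big).
\]
This field equals $\n$ on $D_1$ and $0$ on $D_2$, so $\F(w_*)=-F$. It is bounded together with its gradient, and $|\partial_tw_*|\le C|\dot X|$. By Lemma \ref{l4}, Sobolev's inequality, \eqref{Xdot} and \eqref{M},
\[
ct\le\int_0^tF\le C+C\int_0^t\big(\|\nabla v\|+\|\nabla v\|^2\big)\le C+C\sqrt t .
\]
Thus $t$ is at most a constant $T_1$, and $T\le T_1+\tau=:T_\eta$. A limiting configuration lies in $\K$, so Lemma \ref{l3} and Theorem \ref{thm1}(ii) apply at contact.

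For the last assertion, take for $\sigma_i$ in \eqref{split} the minimizer for $D_i$ alone. This gives $U\le U_\infty+W$. In cases (a) and (b) with $Q_1Q_2<0$, the two densities have opposite signs, so $W<0$. In case (c) each density generates an exact dipole field outside its ball, with moment $-4\pi r_i^3\mathbf e$. Hence
\[
W=4\pi r_1^3r_2^3|\mathbf e|^2\,\frac{1-3\cos^2\theta}{d^3},
\]
which is negative when $3\cos^2\theta>1$.
\end{proof}

\section{Appendix}

The theorems above hold for every weak solution and do not depend on how it is obtained. For the reader's convenience we outline the usual construction; compare \cite{DE,CST,GLS}. The only addition is the term $\F$, which depends smoothly on $X$ while $\e>0$.

Let $\e(X(0))>0$, and let $v_0\in L^2$ be admissible. Choose linearly independent, smooth, compactly supported fields $e_j$ that are admissible for $X(0)$, and whose span is dense among the admissible fields in $H^1$. For a configuration with $\e>0$ and a pair of rigid velocities, choose a smooth, compactly supported, divergence-free extension $\mathbf b[X,\dot X]$, linear in $\dot X$ and smooth in $X$. Its flow $\Lambda_t$ preserves volume and is rigid on each body. So the push-forwards $(\Lambda_t)_*e_j$ are admissible for $X(t)$.

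Look for $v^N=\sum_{j\le N}a_j(t)(\Lambda_t)_*e_j$, with the bodies moved by $v^N$, and impose \eqref{weak} for these $N$ test fields. This is a system of ordinary differential equations for $(a,X,\Lambda)$ with a positive definite mass matrix. Testing with $v^N$ and using Hadamard's formula gives \eqref{energy} with equality.

While $X$ remains in a compact subset of $\{\e>0\}$, the fields $v^N$ are bounded in $L^\infty L^2\cap L^2H^1$. The paths $X^N$ and $\Lambda^N$ are uniformly Lipschitz in time, and each function $\int\rho v^N\cdot(\Lambda^N_t)_*e_j$ is equicontinuous, uniformly in $N$. A subsequence of $v^N$ therefore converges strongly in $L^2_{\rm loc}$ of space-time, and the limit satisfies \eqref{weak} and \eqref{energy}. A diagonal argument over an exhaustion of $\{\e>0\}$ gives a weak solution on an interval $[0,T)$. Either $T=\infty$, or $X$ is unbounded, or $\e(t)\to0$ as $t\uparrow T$. In the settings of Theorems \ref{thm1}(i) and \ref{thm2}, only the last alternative is possible.

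\end{document}
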